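\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\pca}{\mathcal{A}_{p,q,d}}
\newcommand{\Out}{\operatorname{Out}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\df}{\textbf}

\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\numberwithin{equation}{section}

\title[The threshold for draws]{The threshold for draws and ergodicity in high-dimensional percolation games}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The sites of $\Z^d$ are independently traps with probability $p$, targets with
probability $q$, and otherwise open. Two players alternately advance a token by
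one step in a positive coordinate direction; reaching a trap loses and reaching
a target wins. Holroyd, Marcovici and Martin proved that for $d=2$ and $p+q>0$
the game has no draws, or equivalently that an associated probabilistic cellular
automaton is ergodic. They conjectured that this fails in higher dimensions.

We locate the transition for all large $d$, uniformly in both parameters. Put
$\theta=d(1-p-q)(1-q)^{d+1/2}$. If $\theta\le e-C/d$ then there are no draws and
the automaton is ergodic. If $\theta\ge e+C/d$ then draws occur, the automaton
is not ergodic, and we determine the draw probability up to a constant factor.
In particular, without targets the transition is at density $e/d+O(d^{-2})$ of
open sites. The proof uses no reversibility. It rests on a mean-field equation
for a smoothed field of game outcomes, together with an erosion argument of
Toom's type.
\end{abstract}

\maketitle

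\section{Introduction}

We locate the phase transition of the percolation game on the standard oriented
lattice $\Z^d$ when $d$ is large. Outside a narrow window around an explicit
curve in the parameter plane, we decide whether the game can be drawn, and so
whether the corresponding probabilistic cellular automaton (PCA) is ergodic.

\subsection{High-dimensional games and ergodicity}

Fix $p,q\ge0$ with $p+q<1$. Independently, declare each site of $\Z^d$ a
\df{trap}, a \df{target} or \df{open}, with respective probabilities $p$, $q$
and $1-p-q$. Both players see this configuration. Starting at the origin, they
take turns to move a token from its position $x$ to one of
$x+e_1,\dots,x+e_d$. Whoever moves it to a trap loses, and whoever moves it to a
target wins. The game is a \df{draw} if neither player has a winning strategy.

The associated PCA, which we call $\pca$, acts on $\{0,1\}^{\Z^{d-1}}$. At each
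step, each cell $x$ independently becomes $0$ with probability $p$ and $1$ with
probability $q$. With the remaining probability, it becomes $1$ if the cells
$x,x+e_1,\dots,x+e_{d-1}$ were all $0$, and becomes $0$ otherwise. The PCA is
\df{ergodic} if its law converges weakly to one and the same limit from every
initial distribution.

Holroyd, Marcovici and Martin \cite{HMM} introduced this game. Their main
theorem states that for $d=2$ and $p+q>0$ the PCA is ergodic and draws have
probability zero. On certain other lattices in dimensions $d\ge3$ they obtained
draws for $q=0$ and sufficiently small $p$, by a reduction to the hard-core
model. That reduction applies neither to $\Z^d$ with $d\geq 3$ nor to $q>0$.
They conjectured that draws occur on $\Z^d$ all the same, and asked for examples
with targets \cite[Questions 4.1 and 4.2]{HMM}.

Our result describes, for large $d$, the set of $(p,q)$ for which the conclusion
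of their theorem holds. Define
\[
\theta=d\,(1-p-q)\,(1-q)^{d+1/2}.
\]

\begin{thm}\label{main}
There are absolute constants $c_0,C_0>0$ such that the following holds for all
$d\ge C_0$ and all $p,q\geq0$ with $p+q<1$.
\begin{itemize}
\item[(i)] If $\theta\le e-C_0/d$, then $\pca$ is ergodic and the game on $\Z^d$
is almost surely not a draw. The probability that neither player can force a
win within $n$ moves decays exponentially in $n$.
\item[(ii)] If $\theta\ge e+C_0/d$, then $\pca$ is not ergodic, and
\[
c_0\le\frac{\P(\text{\rm draw})}{(1-q)^d\,\min\{1,\sqrt{\theta-e}\}}\le C_0 .
\]
\end{itemize}
\end{thm}

No monotonicity in $p$ or $q$ is available, so each part has to be proved on its
whole range. For the \df{trapping game} ($q=0$) and the \df{target game}
($p=0$), the theorem shows that every transition point satisfies, respectively,
\[
1-p=\frac ed+O(d^{-2})
\qquad\text{and}\qquad
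q=1-\Bigl(\frac ed\Bigr)^{1/(d+3/2)}+O(d^{-2}).
\]
We do not prove that there is only one transition inside these windows, and we
make no claim about small $d$.

The constant $e$ comes from the tree. Put
\[
\kappa=d\,(1-p-q)\,(1-q)^{d-1},\qquad\text{so that }\ \theta=\kappa(1-q)^{3/2}.
\]
On the $d$-ary tree, the reduction in Section \ref{sec:live} leads to a game on
a Galton--Watson tree with Binomial$(d,\kappa/d)$ offspring. This has draws
exactly when $\kappa>(1+1/d)^{d-1}=e+O(1/d)$; see \cite{HM}. The factor
$(1-q)^{3/2}$ is a lattice effect, caused by pairs of sites that can move to a
common target. In the target game, where the critical $q$ is about $(\log d)/d$,
it is larger than our error term.

We prove Theorem \ref{main} by applying the mean-field map a fixed number of
times to the true field of game outcomes. The resulting field $U$ satisfies the
mean-field equation up to a bias of order $1/d$, except at extremely rare
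faults. Near the transition this bias exceeds the restoring force, so it is not
enough to bound it. We show that it is almost constant, and that it has
Lipschitz constant $O(1/d)$. Below the threshold, this implies that the total
influence of a distant boundary is less than $1$. Above the threshold, it
implies that $U$ oscillates with period two, in a way that survives the failure
of any one out-neighbour. That is enough for an erosion argument.

\subsection{Further background}

The planar theorem of \cite{HMM} has been extended to other move sets and to
games with marked edges by Bhasin, Karmakar, Podder and Roy \cite{BKPR1,BKPR2},
and to a neighbourhood of size three by Casse, Marcovici and Poutrel \cite{CMP}.
Games on Galton--Watson trees are treated by Holroyd and Martin \cite{HM}; the
Poisson threshold $e$ goes back to Karp and Sipser \cite{KS}.

The closest analogue of Theorem \ref{main} concerns the hard-core model on
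$\Z^d$. After work of Galvin and Kahn \cite{GK}, Peled and Samotij \cite{PS},
and Hadas and Peled \cite{HP}, the recent preprint \cite{Crit} establishes phase
coexistence at all activities above $(e+o(1))/(2d)$. This matches the uniqueness
bound of Weitz \cite{W}. By \cite{HMM}, it gives the first-order threshold for
the trapping game on the even sublattice of $\Z^{d+1}$. These are results about
Gibbs measures, and they do not apply to the games considered here.

The use of linear forms with zero sum to prove stability under noise is due to
Toom \cite{T}. Cardona-Tob\'on, Sturm and Swart \cite{CSS} have applied Toom's
ideas to a random min-max game. Our faults are dependent, and we need explicit
dependence on $d$, so we prove a version of Toom's theorem by the multi-scale
sparsity method of G\'acs and Reif \cite{GR}; see also \cite{DRS}. The mechanism
that lets a site tolerate one failed neighbour is known for lattice differential
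equations as propagation failure \cite{Ke}.

\subsection{Organization of the paper}

Section \ref{sec:live} reduces the game to a recursion without targets. Section
\ref{sec:mf} derives the mean-field equation. The two parts of Theorem
\ref{main} are proved in Sections \ref{sec:erg} and \ref{sec:draw}, and Section
\ref{sec:open} lists some questions.

\section{Percolation games and live sites}\label{sec:live}

\subsection{Notation}

The \df{level} of $x\in\Z^d$ is $[x]=\sum_i x_i$, and $S_n$ is the set of sites
of level $n$. Distances are measured in the $\ell^1$ norm $\|\cdot\|$. The
\df{children} of $x$ form the set $\Out(x)=\{x+e_1,\dots,x+e_d\}$, and
$\Out^j(x)$ is the set of its \df{descendants} at depth $j$. Let
\[
Af(x)=\frac1d\sum_{y\in\Out(x)}f(y).
\]
The kernel of $A^j$ satisfies $d^{-j}\le A^j(x,z)\le j!\,d^{-j}$ for
$z\in\Out^j(x)$. Such a $z$ has at most $\binom ji$ ancestors in $\Out^i(x)$.

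Two distinct sites have at most one common child. We will also use the following
fact:
\begin{equation}\label{geom}
\text{a site }z\notin\Out(y)\text{ shares a child with at most two children of }y.
\end{equation}
Indeed, if $z$ shares a child with $y+e_i$, then $z-y$ has coordinate sum $1$,
norm $3$, and positive $i$th coordinate.

\subsection{Removing the targets}

Take independent \df{bits} $\tau(x),\omega(x)\in\{0,1\}$, with means $1-q$ and
$(1-p-q)/(1-q)$ respectively. Let $x$ be a target if $\tau(x)=0$, open if
$\tau(x)=\omega(x)=1$, and a trap otherwise. Call $x$ \df{live} if
\[
\ell(x):=\omega(x)\prod_{y\in\Out(x)}\tau(y)
\]
equals $1$. This has probability $\kappa/d$. The \df{bits of level $n$} are the
values of $\omega$ on $S_n$ and of $\tau$ on $S_{n+1}$. They determine $\ell$ on
$S_n$, so different levels of $\ell$ are independent. Let $\cF_n$ be generated
by the bits of levels greater than $n$.

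Given a deterministic \df{boundary condition} in $\{0,1\}^{S_n}$, the
corresponding \df{solution} $M$ agrees with it on $S_n$, and is defined on lower
levels by
\begin{equation}\label{rec}
M(x)=\prod_{y\in\Out(x)}\bigl(1-\ell(y)M(y)\bigr).
\end{equation}
Thus $M(x)$ is $\cF_{[x]}$-measurable. The recursion reverses order. So if two
boundary conditions are ordered, their solutions are ordered on each level, in
alternating directions; we call them an \df{ordered pair}. Write $M^{0,n}$ and
$M^{1,n}$ for the solutions with constant boundary conditions on $S_n$. Every
solution with boundary on a level $n'\ge n$ lies between these two, and
$M^{0,n+1}=M^{1,n}$ on levels up to $n$. Hence
\[
D_n=\P\bigl(M^{0,n}(0)\ne M^{1,n}(0)\bigr)
\]
decreases to a limit $D_\infty$.

\begin{prop}\label{reduce}
We have $\P(\text{\rm draw})=(1-q)^dD_\infty$, and $\pca$ is ergodic if and only
if $D_\infty=0$. The probability that neither player can force a win within
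$n+2$ moves is at most $D_n$.
\end{prop}

\begin{proof}
Stop the game on $S_n$, with prescribed outcomes $\eta\in\{0,1\}^{S_n}$, where
$1$ means a loss for the player about to move. Backward induction gives
\begin{equation}\label{eta}
N(x)=\prod_{y\in\Out(x)}(1-\eta(y)),\qquad
\eta(x)=1-\tau(x)\bigl(1-\omega(x)N(x)\bigr)
\end{equation}
on lower levels, and the first player loses exactly when $N(0)=1$. If $N(0)$
does not depend on the prescribed outcomes, then one player wins even when all
of $S_n$ is awarded to the opponent, and so can force a win in fewer than $n$
moves. Conversely, by K\"onig's lemma a winning strategy wins in a bounded
number of moves. So the game is a draw exactly when $N(0)$ depends on
$\eta|_{S_n}$ for every $n$.

Given a solution of \eqref{eta}, put $M(x)=\prod_{y\in\Out(x)}(1-\omega(y)N(y))$
for $[x]\le n-2$. Then
\begin{equation}\label{NM}
N(x)=M(x)\prod_{y\in\Out(x)}\tau(y),
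\end{equation}
so $M$ satisfies \eqref{rec} below level $n-2$. Conversely, if $M$ satisfies
\eqref{rec} below level $n$, then \eqref{NM} and the second formula of
\eqref{eta} define a solution of \eqref{eta} below level $n$. Thus the game is a
draw exactly when $\tau=1$ on $\Out(0)$ and $M^{0,n}(0)\neq M^{1,n}(0)$ for all
$n$. These two events are independent. This proves the first and last claims.

For ergodicity we argue as in \cite[Section 2.1]{HMM}. After dropping the last
coordinate, successive levels of $\eta$ evolve according to $\pca$. If there are
no draws, then $\eta|_{S_0}$ converges almost surely as $n\to\infty$, to a limit
that does not depend on $\eta|_{S_n}$. If there are draws, the two constant
initial states give ordered values of $\eta(0)$, which differ with probability
at least $(1-p-q)\P(\text{draw})$ for every $n$.
\end{proof}

For two solutions we have
$|M-M'|(x)\le\sum_{y\in\Out(x)}\ell(y)|M-M'|(y)$, and $\ell(y)$ is independent
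of $\cF_{[y]}$. Therefore, below the boundary,
\begin{equation}\label{crude}
\E|M-M'|\le\kappa\,A\,\E|M-M'|.
\end{equation}
In particular $D_n\le\kappa^n$, which proves Theorem \ref{main} when $\kappa<1$.
From now on $\kappa\ge1$. This forces $q\le(\log d)/(d-1)$, so $q^2=o(1/d)$.

\subsection{Three inequalities}

We say that a function of binary variables has \df{differences} $c_i$ if
changing the $i$th variable alters it by at most $c_i$. We use three standard
facts about functions of finitely many independent bits.

\begin{itemize}
\item[(N)] (Newman \cite{N}.) Let $X_i\in\{0,1\}$ be all increasing, or all
decreasing, in the bits. If $f,f'$ have differences $c_i,c_i'$, then
\[
|\Cov(f(X),f'(X))|\le\sum_{i,j}c_ic_j'\Cov(X_i,X_j).
\]
This follows by applying Harris' inequality to $\sum c_iX_i\pm f$ and
$\sum c'_iX_i\pm f'$.
\item[(F)] (Finner \cite{F}.) If each bit affects at most $k$ of the variables
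$Y_i\ge0$, then $\E\prod Y_i\le\prod(\E Y_i^k)^{1/k}$. If also $Y_i\le1$, then
Hoeffding's lemma gives, for real $c_i$,
\[
\P\Bigl(\Bigl|\sum c_i(Y_i-\E Y_i)\Bigr|\ge t\Bigr)
\le2\exp\Bigl(-\frac{2t^2}{k\sum c_i^2}\Bigr).
\]
\item[(M)] (McDiarmid \cite{M}.) A function $f$ of the bits with differences
$c_i$ satisfies $\E e^{t(f-\E f)}\le\exp(t^2\sum c_i^2/8)$ for all real $t$.
\end{itemize}

\section{The mean-field equation}\label{sec:mf}

Put $\delta=\log(\theta/e)$. In this section we assume that $d$ is large and
that
\[
1\le\kappa\le100,\qquad|\delta|\ge1/d .
\]
The letters $c,C$ denote positive absolute constants, which may change from line
to line. They, and the constants implied by $O(\cdot)$, never depend on $C_0$.

\subsection{The mean-field map}

Define
\[
g(s)=\exp\bigl(-\kappa s+\tfrac12q\kappa^2s^2\bigr),\qquad G=g\circ g.
\]
The function $g$ maps $[0,1]$ into itself. On $[-1,2]$ it satisfies
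$c\le-g'\le C$, and its first three derivatives are bounded. Let
$s_*\in[c,1-c]$ be its fixed point in $[0,1]$, and let $\lambda=-g'(s_*)$.

\begin{lem}\label{scalar}
We have $c\le(\lambda-1)/\delta\le C$. For $s\in[0,1]$,
\begin{align}
\log G'(s)&\le\delta+|\delta|/2+2/d-c(s-s_*)^2,\label{Gup}\\
G'(s)&\ge1+c\delta-C(s-s_*)^2\qquad\text{if }\delta>0.\label{Glow}
\end{align}
\end{lem}

\begin{proof}
Note that $\log\kappa=1+\delta+\frac32q+O(q^2)$. With $u_*=\kappa s_*$, we have
$\log u_*+u_*-qu_*^2/2=\log\kappa$ and $\lambda=u_*(1-qu_*)$. Hence
\begin{align*}
\log\lambda+\lambda-1&=\delta+q\bigl(\tfrac32-u_*-\tfrac12u_*^2\bigr)+O(q^2)\\
&=\delta+O(q|\lambda-1|+q^2).
\end{align*}
This gives the first claim, and also $|u_*-1|\le C(|\delta|+q)$.

Put $u=\kappa s$ and $v=\kappa g(s)$, so that $u=\log(\kappa/v)+O(q)$. Then
\begin{align*}
\log G'(s)&=\log\kappa+\log v-v+q(\tfrac12v^2-u-v)+O(q^2)\\
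&=(1-q)\delta-(v-1-\log v)+O(q|v-1|+q^2)\\
&\le(1-q)\delta+1/d-c'(v-1)^2
\end{align*}
for every small enough constant $c'$. Moreover
\[
(v-1)^2\ge\tfrac12(v-u_*)^2-(u_*-1)^2\ge c(s-s_*)^2-C(|\delta|+q^2).
\]
Taking $c'$ small gives \eqref{Gup}. Finally, $G'(s_*)=\lambda^2$ and
$G''(s_*)=g''(s_*)(\lambda^2-\lambda)=O(\delta)$. So \eqref{Glow} follows from
Taylor's theorem and the inequality between arithmetic and geometric means.
\end{proof}

\subsection{One step of the recursion}

Fix $\sigma\in\{0,1\}^{S_n}$. Its \df{update} is the random configuration $M$ on
$S_{n-1}$ given by \eqref{rec}. For $z\in S_n$, let $\P_z$ denote $\P$
conditioned on $z$ being live. This is again a product measure on the bits.

\begin{lem}\label{step}
Let $M$ be the update of $\sigma$, and let $y,y'\in S_{n-1}$ be distinct.
\begin{itemize}
\item[(i)] $\E M(y)=g(A\sigma(y))+h(A\sigma(y))$, where $h:[0,1]\to\R$ depends
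only on $d,p,q$, and has supremum norm and Lipschitz constant $O(1/d)$.
\item[(ii)] Under $\P$ and under each $\P_z$, we have
$0\le\Cov(M(y),M(y'))\le C/d$.
\item[(iii)] If $y$ and $y'$ have a common child $z$, then under $\P$,
\[
\Cov(M(y),M(y'))=\frac\kappa d\,\sigma(z)\,\E M(y)\,\E M(y')+O(d^{-3/2}).
\]
\end{itemize}
\end{lem}

\begin{proof}
(i) Any $j$ children of $y$ have $jd-\binom j2$ children between them. So, with
$s=A\sigma(y)$, inclusion--exclusion gives
\[
\E M(y)=\sum_{j\ge0}\frac{(-\kappa)^j}{j!}\,(1-q)^{-\binom j2}
\prod_{i=0}^{j-1}\Bigl(s-\frac id\Bigr).
\]
By the Bonferroni inequalities, truncating at $j\le\log d$ causes an error
$O(d^{-3})$. For these $j$, the product is within $O(j^3/d)$ of $s^j$ in
$C^1[0,1]$, and $(1-q)^{-\binom j2}=1+q\binom j2+O(q^2j^4)$. Thus the truncated
sum is within $O(1/d)$ in $C^1[0,1]$ of $e^{-\kappa s}(1+q\kappa^2s^2/2)$, and
hence of $g$. Define $h$ by the claimed identity at multiples of $1/d$, and
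interpolate linearly.

(ii) Under any of these measures, $\Var\ell(v)\le2\kappa/d$. For $v\ne v'$, the
covariance of $\ell(v)$ and $\ell(v')$ is $O(q/d^2)$ if $v,v'$ share a child,
and zero otherwise. Among the pairs in $\Out(y)\times\Out(y')$, at most one has
$v=v'$, and by \eqref{geom} at most $3d$ others share a child. The upper bound
now follows from (N), and the lower bound from Harris' inequality.

(iii) Write $M(y)=XY$ and $M(y')=XY'$, where $X=1-\sigma(z)\ell(z)$ and $Y,Y'$
are the products over the other children. The same count shows that
$\Cov(Y,Y')$, $\Cov(X,Y)$, $\Cov(X,Y')$ and $\Cov(X,YY')$ are all $O(q/d)$. So
the covariance in question is $\E X\,(1-\E X)\,\E Y\,\E Y'+O(q/d)$, which gives
the claim.
\end{proof}

\subsection{The smoothed field and its bias}

For a function $f$ with values in $[0,1]$, put $Tf=g(Af)$. The operator $T$
reverses order, and $|Tf-Tf'|\le CA|f-f'|$. If $f$ and $f'$ are ordered, then
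also $|Tf-Tf'|\ge cA|f-f'|$. Fix
\[
J=20 .
\]
For a site $x$ and a configuration $\sigma$ on level $[x]+J+1$, with update $M$,
define the \df{bias}
\[
b(\sigma)=\E\,T^JM(x)-T^{J+1}\sigma(x).
\]

\begin{prop}\label{bias}
There is a number $\beta=O(1/d)$, depending only on $d,p,q$, such that for all
$\sigma,\sigma'$,
\begin{align}
|b(\sigma)-b(\sigma')|&\le\frac Cd\,A^{J+1}|\sigma-\sigma'|(x),\label{blip}\\
|b(\sigma)-\beta|&\le\frac Cd\Bigl(A^J|A\sigma-s_*|(x)+d^{-1/2}\Bigr).\label{bconst}
\end{align}
\end{prop}

\begin{proof}
Call a function $\Psi$ of several variables in $[0,1]$ \df{tame} if the supremum
norms of $\Psi$ and of all its partial derivatives of orders one and two have
sum at most $C$. Coordinates are tame. Tameness is preserved, with a larger
constant, by convex combinations, products, and composition with $g$ or $g'$.
For tame $\Psi$, fixed $f$ and random $\zeta$, Taylor's theorem gives
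\begin{equation}\label{taylor}
\E\Psi(f+\zeta)=\Psi(f)+\sum_w\partial_w\Psi(f)\,\E\zeta(w)
+O\bigl(\max_w\E\zeta(w)^2\bigr).
\end{equation}

\emph{Proof of \eqref{blip}.} It suffices to take $\sigma,\sigma'$ differing at
a single site $z\in\Out^{J+1}(x)$, with $\sigma(z)=0$, and to bound the left
side by $Cd^{-J-2}$. Let $Y$ be the set of parents of $z$ in $\Out^J(x)$, so
that $|Y|\le J+1$.

Write $V(f)=T^Jf(x)$ and $H_y=d^J\partial_yV$. By the chain rule, $H_y(f)$ is a
sum, over at most $J!$ paths from $x$ to $y$, of products of $J$ values of the
functions $g'(AT^jf)$, $0\le j<J$. It is therefore a tame function of $Af$. In
particular, the numbers $c(y')=\sup|\partial_{y'}H_y|$ satisfy $c(y')\le C/d$
and $\sum_{y'}c(y')\le C$.

On $\Out^J(x)$, the updates of $\sigma$ and $\sigma'$ satisfy $M'=(1-\ell(z))M$
on $Y$ and agree elsewhere. Hence
\begin{align*}
V(M')-V(M)&=-d^{-J}\ell(z)\sum_{y\in Y}M(y)\bigl(H_y(M)+O(1/d)\bigr),\\
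V(T\sigma')-V(T\sigma)&=d^{-J-1}\sum_{y\in Y}g'(A\sigma(y))\,H_y(T\sigma)
+O(d^{-J-2}).
\end{align*}
So it is enough to show that, for $y\in Y$,
\begin{equation}\label{palm}
\frac\kappa d\,\E_z[M(y)H_y(M)]=-\frac1d\,g'(A\sigma(y))\,H_y(T\sigma)+O(d^{-2}).
\end{equation}

By (N) and Lemma \ref{step}(ii), the covariance of $M(y)$ and $H_y(M)$ under
$\P_z$ is $O(1/d)$. Each value of $AM$ has variance $O(1/d)$ under $\P_z$, so
$\E_zH_y(M)=H_y(\E_zM)+O(1/d)$ by \eqref{taylor}. Now let
$y'\in\Out^J(x)\setminus Y$. By \eqref{geom}, setting the bits that make $z$
live can alter $\ell$ at no more than two children of $y'$, and does so with
probability $O(1/d)$. Thus $\E_zM(y')=T\sigma(y')+O(1/d)$. The sites of $Y$ have
total weight $\sum_{y'\in Y}c(y')=O(1/d)$, so
$H_y(\E_zM)=H_y(T\sigma)+O(1/d)$. Finally, Lemma \ref{step}(i) gives
\[
\frac\kappa d\,\E_zM(y)=\E[M(y)-M'(y)]=-\frac1d\,g'(A\sigma(y))+O(d^{-2}).
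\]
Together these prove \eqref{palm}.

\emph{Proof of \eqref{bconst}.} Put $\bar M=\E M$. On $\Out^{J-1}(x)$ define
\[
\xi=AM-A\bar M,\qquad a=AT\sigma,\qquad Z=TM-T^2\sigma .
\]
By (F) with $k=3$, we have $\E|\xi|^j=O(d^{-j/2})$ for $j\le4$. Since
$AM=a+A[h(A\sigma)]+\xi$,
\begin{equation}\label{Z}
Z=g'(a)\bigl(\xi+A[h(A\sigma)]\bigr)+\tfrac12g''(a)\xi^2
+O\bigl(|\xi|^3+|\xi|/d+d^{-2}\bigr).
\end{equation}
Each value of $A[g'(a)\xi]$ is a combination of at most $d^2$ values of
$M-\bar M$, with coefficients $O(d^{-2})$. By (F) with $k=6$, it has second
moment $O(d^{-2})$. The rest of $Z$ is $O(1/d+\xi^2)$, so
$\E(AZ)^2=O(d^{-2})$.

Now $T^JM(x)$ is a tame function of $ATM=AT^2\sigma+AZ$. Write
$\langle\cdot\rangle$ for the average over directed paths
$x=x_0,x_1,\dots,x_{J-1}$. By \eqref{taylor} and the chain rule,
\begin{equation}\label{chain}
b(\sigma)=\Bigl\langle\E Z(x_{J-1})\prod_{k=0}^{J-2}
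g'\bigl(AT^{J-k}\sigma(x_k)\bigr)\Bigr\rangle+O(d^{-2}).
\end{equation}

Let $\epsilon=|A\sigma-s_*|$. Then $|AT^j\sigma-s_*|\le CA^j\epsilon$ for
$j\le J$. Also $\bar M=s_*+O(\epsilon+1/d)$ and
$h(A\sigma)=h(s_*)+O(\epsilon/d)$. Writing $\bar M_i=\bar M(w+e_i)$, we get from
Lemma \ref{step}(iii) that
\begin{align*}
\E\xi(w)^2&=\frac1{d^2}\sum_i\bar M_i(1-\bar M_i)
+\frac\kappa{d^3}\sum_{i\ne j}\sigma(w+e_i+e_j)\bar M_i\bar M_j+O(d^{-3/2})\\
&=\frac{s_*-s_*^2+\kappa s_*^3}d+O\Bigl(\frac{A\epsilon(w)}d+d^{-3/2}\Bigr).
\end{align*}
So \eqref{Z} gives $\E Z=\beta_0+O(A\epsilon/d+d^{-3/2})$, where
\[
\beta_0=g'(s_*)h(s_*)+\frac{g''(s_*)}{2d}\,(s_*-s_*^2+\kappa s_*^3).
\]
The $k$th factor in \eqref{chain} is $-\lambda+O(A^{J-k}\epsilon(x_k))$, and
$\langle A^{J-k}\epsilon(x_k)\rangle=A^J\epsilon(x)$. This proves \eqref{bconst}
with $\beta=(-\lambda)^{J-1}\beta_0$.
\end{proof}

Now let $M$ be a solution with boundary on $S_n$. Its \df{smoothed field} is
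\[
U=T^JM .
\]
This is defined at the sites $x$ whose \df{height} $n-J+1-[x]$ is at least $1$.
At heights at least $2$, put
\[
B(x)=\E[U(x)\mid\cF_{[x]+J+1}]-TU(x).
\]
This is the bias evaluated at the restriction of $M$ to level $[x]+J+1$, so
$|B|\le C/d$. For an ordered pair of solutions, the properties of $T$ and
\eqref{blip} give
\begin{equation}\label{pair}
cA^J|M-M'|\le|U-U'|\le CA^J|M-M'|,\qquad|B-B'|\le\frac Cd\,A|U-U'|.
\end{equation}

\subsection{Faults}

Let $\nu=|AM-ATM|$. By (F) and Lemma \ref{step}(i), there is a constant $C_1$
with $\E[\nu(w)\mid\cF_{[w]+2}]\le C_1d^{-1/2}$. Call a site $x$ of height at
least $2$ a \df{fault} if
\[
|U(x)-TU(x)-B(x)|>d^{-2}\qquad\text{or}\qquad A^{J-1}\nu(x)>(C_1+1)d^{-1/2}.
\]

\begin{lem}\label{faults}
If the sites of a finite set $Y$ are at pairwise distances greater than $2J+4$,
then they are all faults with probability at most $\exp(-d^{10}|Y|)$.
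\end{lem}

\begin{proof}
Condition on $\cF_{[x]+J+1}$, which determines the faults on all levels above
$[x]$. Both $U(x)$ and $A^{J-1}\nu(x)$ are then functions of $M$ on $\Out^J(x)$,
with differences $O(d^{-J})$. These values of $M$ depend on at most $2d^{J+2}$
bits, each of which affects a bounded number of them. By (M), the conditional
probability of a fault at $x$ is at most $4\exp(-cd^{J-6})\le\exp(-d^{10})$.
Distinct sites of $Y$ on one level use disjoint sets of bits. The lemma follows
by conditioning level by level.
\end{proof}

Call $x$ \df{$t$-clean} if it has height at least $t$ and there is no fault in
$\Out^j(x)$ for $0\le j<t$. Its descendants at depth $j<t$ are then
$(t-j)$-clean. Observe that
\[
|AM-AU|\le\sum_{j<J}|AT^jM-AT^{j+1}M|\le C\sum_{j<J}A^j\nu .
\]
At a $(J+2)$-clean site $x$, it follows that
\[
A^J|AM-s_*|(x)\le A^{J+1}|U-s_*|(x)+Cd^{-1/2}.
\]
Writing $\tilde g=g+\beta$, we deduce from \eqref{bconst} that at such a site
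\begin{equation}\label{eq}
|U(x)-\tilde g(AU(x))|\le\frac Cd\Bigl(A^{J+1}|U-s_*|(x)+d^{-1/2}\Bigr).
\end{equation}
This is our mean-field equation.

It is convenient to change coordinates. The fixed point $\tilde s$ of $\tilde g$
is $s_*+O(1/d)$, and $\tilde G=\tilde g\circ\tilde g$ satisfies
$\tilde G'=G'+O(1/d)$. Put
\[
\phi(s)=s-\tilde g(s).
\]
Then $\phi(\tilde s)=0$ and $1\le\phi'\le C$, and $|\phi|\le2$ on $[0,1]$. In
this coordinate $\tilde g$ becomes $-F$, where $F$ is the increasing Lipschitz
function on $\phi([0,1])$ given by
\[
F(\phi(s))=-\phi(\tilde g(s))=\phi(s)+\int_{\tilde s}^s(\tilde G'-1).
\]
Let $\delta_+=\max\{\delta,1/d\}$. For $y\ne0$, Lemma \ref{scalar} gives
\begin{align}
0\le F(y)/y&\le1+C\delta_+-cy^2,\label{Fup}\\
F(y)/y&\ge1+c\delta-Cy^2\qquad\text{if $d\delta$ is sufficiently large.}\label{Flow}
\end{align}
Equation \eqref{eq} becomes
\begin{equation}\label{eq2}
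\bigl|\phi(U(x))+F(\phi(AU(x)))\bigr|
\le\frac Cd\Bigl(A^{J+1}|\phi(U)|(x)+d^{-1/2}\Bigr).
\end{equation}

For $t\ge1$, put $a_t=(\delta_++1/t)^{1/2}$. Then $a_t-a_{t+1}$ lies between
$1/(4t^2a_t)$ and $1/(t^2a_t)$, so
\begin{equation}\label{at}
a_t-a_{t+1}\le a_t^3,\qquad a_t-a_{t+1}+\delta_+a_t\ge a_t^3/8 .
\end{equation}

\begin{lem}\label{burn}
There is an absolute constant $C_2$ such that, for every solution and every
$t$-clean site $x$, we have $|\phi(U(x))|\le C_2a_t$.
\end{lem}

\begin{proof}
Decrease $c$ in \eqref{Fup} so that $y(1+C\delta_+-cy^2)$ is increasing on
$[0,3]$. We use induction on $t$; the case $t=1$ holds if $C_2\ge2$.

Let $x$ be $(t+1)$-clean. There is nothing to prove unless $C_2a_{t+1}<2$. In
that case $C_2a_t\le3$, and $t\ge2J$ if $C_2$ is large. By induction and the
monotonicity of $\phi$, we have $|\phi(AU(x))|\le C_2a_t$ and
$A^{J+1}|\phi(U)|(x)\le C_2a_{t-J}\le2C_2a_t$. Since
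$1/d\le\delta_+\le a_t^2$, the bounds \eqref{Fup} and \eqref{eq2} give
\[
|\phi(U(x))|\le C_2a_t-C_2a_t^3\,(cC_2^2-C).
\]
By \eqref{at}, this is at most $C_2a_{t+1}$ when $C_2$ is large.
\end{proof}

\section{Ergodicity below the threshold}\label{sec:erg}

In this section $\theta\le e-C_0/d$ and $\kappa\ge1$. Thus $\kappa\le3$,
$\delta\le-C_0/(3d)$ and $\lambda<1$.

\subsection{Influences}

For $z\in\Out^n(0)$, let $I_n(z)$ be the maximum of $\P(M(0)\ne M'(0))$ over
pairs of boundary conditions on $S_n$ that differ only at $z$. Conditioning on
$\cF_n$ and changing the values on $S_n$ one at a time, we obtain the usual
Dobrushin-type bound
\begin{equation}\label{dob}
D_{n+k}\le D_k\sum_zI_n(z).
\end{equation}
So it suffices to find one $n$ for which the sum is less than $1$. By
\eqref{crude}, $I_n(z)\le\kappa^nA^n(0,z)$. Information about $U$ improves this
bound.

\begin{lem}\label{infl}
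Let $n_0\ge J$ and $1/d\le\Delta\le1$. Suppose that
\[
\P(|U(0)-s_*|>\Delta)\le e^{-d^5}
\]
for every boundary condition on every level $n\ge n_0$. Then for
$n_0\le n\le d^3$,
\[
I_n(z)\le C^{n_0}(\lambda+C\Delta)^nA^n(0,z).
\]
\end{lem}

\begin{proof}
Two boundary conditions differing only at $z$ give an ordered pair. Put
$w=\E|U-U'|=|\E(U-U')|$. On level $n-n_0$, the bounds \eqref{crude} and
\eqref{pair} give $w(x)\le C^{n_0}A^{n_0}(x,z)$. On lower levels, the hypothesis
applies at each child of $x$, so \eqref{pair} gives
\[
w(x)\le\E|TU-TU'|(x)+\E|B-B'|(x)\le(\lambda+C\Delta)Aw(x)+2de^{-d^5}.
\]
Now iterate this bound. The additive terms contribute at most $C^nde^{-d^5}$.
This is smaller than the main term, because $\lambda\ge c$,
$A^n(0,z)\ge d^{-n}$ and $n\le d^3$. Finally,
$\P(M(0)\ne M'(0))\le Cw(0)$ by \eqref{crude} and \eqref{pair}.
\end{proof}

Lemma \ref{burn} does not supply a small enough $\Delta$ to finish directly. It
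does, however, allow us to prove concentration over times much longer than $d$.
Put $n_1=\lceil d^{9/8}\rceil$.

\begin{lem}\label{conc}
For every boundary condition on $S_n$ with $J\le n\le2n_1$,
\[
\P\bigl(|U(0)-\E U(0)|>d^{-3}\bigr)\le e^{-d^6}.
\]
\end{lem}

\begin{proof}
Take $t=\lceil\sqrt d\,\rceil$. By Lemma \ref{faults}, a site of height at least
$t$ is $t$-clean except with probability at most $d^te^{-d^{10}}$. By Lemma
\ref{burn}, we may therefore apply Lemma \ref{infl} with $n_0=t+J$ and
$\Delta=Cd^{-1/4}$. Together with the crude bound, this gives
\[
I_k(z)\le\min\{3^k,\exp(Cd^{7/8})\}\,A^k(0,z),\qquad k\le2n_1.
\]

For $J\le k<n$, the conditional expectation $\E[U(0)\mid\cF_k]$ is a function of
$M|_{S_k}$. By \eqref{pair}, its differences $c_k(z)$ are at most
$C\sum_yA^J(0,y)I_{k-J}(z-y)$. Hence
\[
\sum_zc_k(z)^2\le C\min\{9^k,\exp(Cd^{7/8})\}\max_zA^k(0,z)\le Cd^{-J}.
\]
For the last step, note that $\max_zA^k(0,z)$ is non-increasing in $k$ and at
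most $(k/d)^k$. Use the first term in the minimum if $k\le d/30$, and the second
otherwise.

Each bit of level $k+1$ affects at most $d^2$ values of $M|_{S_k}$, and each
such value depends on at most $2d^2$ of these bits. Given $\cF_{k+1}$, regard
$\E[U(0)\mid\cF_k]$ as a function of these bits. By the Cauchy--Schwarz
inequality, its squared differences have sum at most $Cd^{4-J}$. Applying (M) on
each level in turn, we get
$\E e^{u(U(0)-\E U(0))}\le\exp(Cu^2d^{6-J})$ for all real $u$. The lemma follows
from Markov's inequality.
\end{proof}

\subsection{Proof of ergodicity}

\begin{proof}[Proof of Theorem \ref{main}(i)]
For $i=0,1$, let $m^i_n$ be the mean of $U(0)$ for the solution $M^{i,n}$, and
put $\gamma_n=|m^0_n-m^1_n|$. By translation invariance, Lemma \ref{conc} and
\eqref{pair}, for $J\le n\le2n_1$ we can write
\[
m^i_{n+1}=g(m^i_n)+\beta^i_n,\qquad|\beta^i_n|\le\frac Cd,\qquad
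|\beta^0_n-\beta^1_n|\le\frac Cd\,\gamma_n+Cd^{-3}.
\]
In particular $\gamma_{n+1}\le C\gamma_n+Cd^{-3}$. The map
$s\mapsto g(g(s)+\beta_n^0)$ has derivative $G'+O(1/d)$. So, for $n<2n_1$,
\[
\gamma_{n+2}\le\Bigl(\max_{[0,1]}G'+\frac Cd\Bigr)\gamma_n+Cd^{-3}
\le\Bigl(1-\frac1d\Bigr)\gamma_n+Cd^{-3},
\]
by \eqref{Gup}, provided $C_0$ is large. Hence $\gamma_{n_1}\le Cd^{-2}$. Since
$m^1_{n_1}=m^0_{n_1+1}=g(m^0_{n_1})+O(1/d)$, both $m^0_{n_1}$ and $m^1_{n_1}$
equal $s_*+O(1/d)$.

For any boundary condition on a level $n\ge n_1$, the value $U(0)$ lies between
its values for $M^{0,n_1}$ and $M^{1,n_1}$. By Lemma \ref{conc}, the hypothesis
of Lemma \ref{infl} now holds with $n_0=n_1$ and $\Delta=C/d$. If $C_0$ is
large, Lemma \ref{scalar} gives $\lambda+C\Delta\le1-1/d$. For $n=d^3$ we obtain
\[
\sum_zI_n(z)\le C^{n_1}e^{-d^2}\le\tfrac12 .
\]
By \eqref{dob}, $D_k\le2^{-\lfloor k/d^3\rfloor}$ for all $k$. Proposition
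\ref{reduce} completes the proof.
\end{proof}

\section{Draws above the threshold}\label{sec:draw}

\subsection{An erosion lemma}

Let $R,\Lambda\ge1$. Let $L_1,\dots,L_m$ be linear forms on $\R^d$ with
$\sum_iL_i=0$ and $|L_i(v)|\le\Lambda\|v\|$. Define
\[
R_0=R,\qquad R_{j+1}=2^{j+12}\Lambda^2R_j,\qquad H=\sum_{j\ge1}2^{-j}\log V_j,
\]
where $V_j$ is the number of sites within distance $2R_j$ of the origin. We have
$\log V_j\le\min\{d\log(4R_j+1),\,2R_j\log(2d+1)\}$. So $H=O(d\log d)$ if
$R,\Lambda\le d$. If $R$ and $\Lambda$ are fixed, then $H=o(d)$ by dominated
convergence.

\begin{lem}\label{erode}
Let $\cB$ and $\cE$ be random subsets of $\Z^d$, with the levels of $\cB$
bounded above. Suppose that the following hold.
\begin{itemize}
\item[(a)] $\P(Y\subseteq\cE)\le\varepsilon^{|Y|}$ for every finite $Y$ with
pairwise distances at least $2R$.
\item[(b)] For every $x\in\cB$ at distance more than $R$ from $\cE$, and every
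$i$, there is a descendant $x'\in\cB$ of $x$ with $0<\|x'-x\|\le R$ and
$L_i(x'-x)\ge\|x'-x\|$.
\end{itemize}
Then $\P(x\in\cB)\le2\varepsilon e^{2H}$ for every $x$.
\end{lem}

\begin{proof}
Put $\cE_0=\cE$, $\cB_0=\cB$ and $K_j=40\Lambda R_j$. Let $\cE_{j+1}$ consist of
those $y\in\cE_j$ for which some $y'\in\cE_j$ satisfies
$10R_j\le\|y-y'\|\le2R_{j+1}$. Let $\cB_{j+1}$ consist of the sites of $\cB_j$
at distance more than $K_j$ from $\cE_j$. Put $v_j=\frac12+2^{-j-1}$.

We claim that for every $x\in\cB_j$ at distance more than $R_j$ from $\cE_j$,
and every $i$, there is a descendant $x'\in\cB_j$ with
\[
0<\|x'-x\|\le R_j,\qquad L_i(x'-x)\ge v_j\|x'-x\|.
\]
Call this a \df{$j$-step of type $i$}. For $j=0$ the claim is (b).

Assume the claim for $j$. Fix $i$, and let $x\in\cB_{j+1}$ be at distance more
than $R_{j+1}$ from $\cE_{j+1}$. The set $Y$ of points of $\cE_j$ within
distance $R_{j+1}$ of $x$ has diameter less than $10R_j$. We build a path of
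$j$-steps from $x$, of total length between $R_{j+1}/4$ and $R_{j+1}/2$. The
points of $\cE_j\setminus Y$ are further than $K_j$ from any such path. If $Y$
is empty, we simply use steps of type $i$.

Otherwise fix $y\in Y$, and call the levels within $K_j$ of $[y]$ the
\emph{zone}. From sites outside the zone, take steps of type $i$. This is
possible because such sites are further than $R_j$ from $Y$. If the path meets
the zone, let $w$ be its first site there. Then $\|w-y\|\ge K_j-R_j$, either
because $w=x\in\cB_{j+1}$ or because the preceding site was below the zone.
Since the forms sum to zero, we can choose $i'$ with $L_{i'}(w-y)\ge0$. Take
steps of type $i'$ while in the zone. After travelling a distance $s$ from $w$
in this way, the distance to $y$ is at least
\[
\max\Bigl\{K_j-R_j-s,\ \frac s{2\Lambda}\Bigr\}\ge\frac{K_j-R_j}{2\Lambda+1}\ge13R_j,
\]
so the next step is always available.

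Stop at the first site $x'$ with $\|x'-x\|\ge R_{j+1}/4$ whose level differs
from $[y]$ by more than $2K_j$. Then
$\|x'-x\|\le R_{j+1}/4+5K_j\le R_{j+1}/2$, and $x'\in\cB_{j+1}$. The steps taken
from the zone have total length at most $3K_j$, so
\[
L_i(x'-x)\ge v_j\|x'-x\|-6\Lambda K_j\ge v_{j+1}\|x'-x\|.
\]
This proves the claim.

Suppose that $x\in\cB$ is at distance more than $R_{j+1}$ from $\cE_j$ for every
$j$. Then $x$ lies in every $\cB_j$, and the construction produces sites of
$\cB$ on arbitrarily high levels. This is impossible, so
\[
\P(x\in\cB)\le\sum_{j\ge0}V_{j+1}\sup_y\P(y\in\cE_j).
\]
By induction, if $y\in\cE_j$ then $\cE$ contains a set of $2^j$ sites within
distance $4R_j$ of $y$, with pairwise distances at least $2R$. This set belongs
to a deterministic list of at most $N_j$ sets, where $N_0=1$ and
$N_{j+1}=V_{j+1}N_j^2$. Since $V_{j+1}N_j\le N_{j+1}\le\exp(2^{j+1}H)$,
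assumption (a) gives $\P(x\in\cB)\le\sum_j(\varepsilon e^{2H})^{2^j}$. This
proves the lemma if $\varepsilon e^{2H}\le\frac12$, and otherwise there is
nothing to prove.
\end{proof}

\subsection{The range $\kappa\le100$}

\begin{prop}\label{near}
If $C_0$ is large, $\theta\ge e+C_0/d$ and $\kappa\le100$, then
$c\sqrt\delta\le D_\infty\le C\sqrt\delta$.
\end{prop}

\begin{proof}
Here $\delta_+=\delta\ge cC_0/d$. Consider the solution $M^{1,n}$, and put
\[
\psi(x)=(-1)^{n-[x]}\phi(U(x)).
\]
Call a site $x$ of height $t\ge1$ \df{good} if $\psi(x)\ge c_2a_t$, and \df{bad}
otherwise, where $c_2$ is a small absolute constant. We claim that a bad site
$x$ with no fault within distance $d$ has at least two bad children.

Suppose first that $x$ has height at most $2J+2$. Since $U=TU+O(1/d)$ away from
faults, we have $U(x)=g^k(1)+O(1/d)$, where $k=n-[x]\le4J$ and $g^k$ is the
$k$th iterate. As $1-s_*\ge c$ and $-g'\ge c$, we have
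$(-1)^k(g^k(1)-s_*)\ge c$. So $x$ is in fact good if $c_2$ is small.

Now let $x$ have height $t+1$, where $t\ge2J+2$, and suppose that it has at most
one bad child. The site $x$ is $\min\{t+1,d\}$-clean, and $1/d\le\delta$. So
Lemma \ref{burn} gives $|\psi|\le Ca_t$ at all descendants of $x$ of depth at
most $J+1$. Thus the right side of \eqref{eq2} is $O(a_t/d)$. Replacing the
value of $U$ at the bad child, if there is one, by the threshold value for
goodness alters $AU(x)$ by $O(a_t/d)$. Since $\phi$ and $F$ are increasing and
Lipschitz, \eqref{Flow} and \eqref{eq2} give
\[
\psi(x)\ge c_2a_t\bigl(1+c\delta-Cc_2^2a_t^2\bigr)-Ca_t/d .
\]
We may assume that $c\le1$. Then \eqref{at} yields
\[
\psi(x)-c_2a_{t+1}\ge c_2a_t^3\bigl(c/8-Cc_2^2\bigr)-Ca_t/d .
\]
Fix $c_2$ so that the bracket is positive. Since $a_t^2\ge\delta$, the right
side is non-negative when $C_0$ is large. So $x$ is good, and the claim is
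proved.

Apply Lemma \ref{erode} to the bad sites and the faults, with $R=\Lambda=d$ and
\[
L_i(v)=[v]-dv_i,\qquad i=1,\dots,d.
\]
Condition (a) holds with $\varepsilon=e^{-d^{10}}$ by Lemma \ref{faults}. A site
$x$ with two bad children has, for each $i$, a bad child $x+e_j$ with $j\ne i$,
and $L_i(e_j)=1$. This gives (b). So the origin is bad with probability at most
$e^{-d^9}$.

In the notation of Section \ref{sec:erg}, it follows that
$(-1)^n(m^1_n-\tilde s)\ge c\sqrt\delta$ for all $n\ge J$. Hence
$\gamma_n=|m^1_n-m^1_{n-1}|\ge c\sqrt\delta$ for $n>J$. On the other hand, for
large $n$ the origin is $d$-clean for both $M^{0,n}$ and $M^{1,n}$, except with
probability at most $2d^de^{-d^{10}}$. So $\gamma_n\le C\sqrt\delta$ by Lemma
\ref{burn}. Finally, $cD_{n-J}\le\gamma_n\le CD_{n-J}$ by \eqref{pair}.
\end{proof}

\subsection{The range $\kappa\ge100$}

When $\kappa$ is comparable to $d$, a single child can decide the outcome. We
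therefore use a different family of linear forms. Section \ref{sec:mf} is not
needed here.

\begin{prop}\label{far}
If $d$ is large and $\kappa\ge100$, then $D_\infty\ge1/2$.
\end{prop}

\begin{proof}
Let $M=M^{1,n}$. A site $w$ with $n-[w]$ odd and positive is now called
\df{good} if $AM(w)\ge1/8$, and \df{bad} otherwise. Every site of $S_{n-1}$ is
good. Partition $\{1,\dots,d\}$ into sets $Q_1,Q_2,Q_3$, each of size at least
$d/4$. Let $\cE$ be the set of bad sites $w$ such that, for some $i$, all the
sites $w+e_a+e_b$ with $a\in Q_i$ and $1\le b\le d$ are good.

To bound the probability that $w\in\cE$, condition on $\cF_{[w]+3}$. This
determines whether there is such an $i$; suppose that there is, and fix one. For
a good site $y$ on level $[w]+2$, inequality (F) with $k=2$ shows that $M(y)=1$
with conditional probability at most $(1-\kappa/d)^{d/16}\le e^{-\kappa/16}$.
Since $\ell(y)$ is independent of $\cF_{[y]}$, for each $a\in Q_i$ we have
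$M(w+e_a)=0$ with conditional probability at most
$\kappa e^{-\kappa/16}\le1/4$. The bits involved sit at depth at most $4$ from
$w$, so each affects at most four of the variables $M(w+e_a)$. If $w$ is bad,
fewer than half of these variables equal $1$. By (F), this has conditional
probability at most $\varepsilon=2e^{-d/128}$.

The $\sigma$-field $\cF_{[w]+3}$ determines $\cE$ on all higher levels, and
sites on one level at distance more than $8$ use disjoint bits. So condition (a)
of Lemma \ref{erode} holds with $R=5$. Condition (b) holds with $\Lambda=4$ and
\[
L_i(v)=6\sum_{a\in Q_i}v_a-2[v],\qquad i=1,2,3,
\]
because $L_i(e_a+e_b)\ge2$ for $a\in Q_i$. As $H=o(d)$, each site is bad with
probability at most $e^{-cd}$.

For odd $n$ it follows that $\E M^{1,n}(0)\le e^{-\kappa/16}+e^{-cd}$. For even
$n$, a union bound over the children gives
\[
\E M^{1,n}(0)\ge1-\kappa\bigl(e^{-\kappa/16}+e^{-cd}\bigr)\ge\tfrac34-de^{-cd}.
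\]
Hence $D_n=|\E M^{1,n}(0)-\E M^{1,n-1}(0)|\ge1/2$ for all $n\geq2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(ii)]
If $\kappa\le100$, then $\delta$ is comparable to $\min\{1,\theta-e\}$. If
$\kappa\ge100$, then $\theta\ge e+1$. In both cases, Propositions \ref{near} and
\ref{far} show that $D_\infty$ is comparable to $\min\{1,\sqrt{\theta-e}\}$. Now
apply Proposition \ref{reduce}.
\end{proof}

\section{Open questions}\label{sec:open}

\subsection{A single critical curve}
For large $d$ and fixed $q$, is the set of $p$ with positive draw probability an
interval? This is the analogue for $\Z^d$ of \cite[Question 4.3]{HMM}. Theorem
\ref{main} confines any failure to the window $|\theta-e|\le C_0/d$. Our proof
of draws stops at this scale because one child has weight $1/d$, which outweighs
the restoring force once $\delta$ is much smaller than $1/d$.

\subsection{Critical behaviour}
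Does the square-root law of Theorem \ref{main}(ii), measured from the true
transition point, persist inside the window? What is the coefficient of $d^{-2}$
in the threshold of the trapping game?

\subsection{Targets on the even sublattice}
Is there an analogue of Theorem \ref{main}(ii), with $q>0$, for the moves
$x\mapsto x+e_d\pm e_i$ of \cite{HMM}? Our erosion argument uses the lack of
central symmetry of $\{e_1,\dots,e_d\}$, while the hard-core correspondence
requires $q=0$.

\begin{thebibliography}{99}

\bibitem{BKPR1} D. Bhasin, S. Karmakar, M. Podder and S. Roy.
On a class of PCA with size-3 neighborhood and their applications in percolation
games. \emph{Electron. J. Probab.} 28 (2023), no.~143.

\bibitem{BKPR2} D. Bhasin, S. Karmakar, M. Podder and S. Roy.
Generalized percolation games on the 2-dimensional square lattice, and
ergodicity of associated probabilistic cellular automata. arXiv:2405.12199.

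\bibitem{CSS} N. Cardona-Tob\'on, A. Sturm and J. M. Swart.
A min-max random game on a graph that is not a tree. arXiv:2409.02660.

\bibitem{CMP} J. Casse, I. Marcovici and M. Poutrel.
Ergodicity of the hard-core PCA with a random walk method. arXiv:2506.18632.

\bibitem{Crit} \emph{The critical activity of the lattice hard-core model.}
Preprint, arXiv:2612.37337.

\bibitem{DRS} B. Durand, A. Romashchenko and A. Shen.
Fixed-point tile sets and their applications.
\emph{J. Comput. System Sci.} 78 (2012), 731--764.

\bibitem{F} H. Finner.
A generalization of H\"older's inequality and some probability inequalities.
\emph{Ann. Probab.} 20 (1992), 1893--1901.

\bibitem{GR} P. G\'acs and J. Reif.
A simple three-dimensional real-time reliable cellular array.
\emph{J. Comput. System Sci.} 36 (1988), 125--147.

\bibitem{GK} D. Galvin and J. Kahn.
On phase transition in the hard-core model on $\Z^d$.
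\emph{Combin. Probab. Comput.} 13 (2004), 137--164.

\bibitem{HP} D. Hadas and R. Peled.
On the critical fugacity of the hard-core model on regular bipartite graphs.
arXiv:2603.27144.

\bibitem{HMM} A. E. Holroyd, I. Marcovici and J. B. Martin.
Percolation games, probabilistic cellular automata, and the hard-core model.
\emph{Probab. Theory Related Fields} 174 (2019), 1187--1217. arXiv:1503.05614.

\bibitem{HM} A. E. Holroyd and J. B. Martin.
Galton--Watson games. arXiv:1904.04150.

\bibitem{KS} R. M. Karp and M. Sipser.
Maximum matchings in sparse random graphs.
In \emph{Proc. 22nd FOCS} (1981), 364--375.

\bibitem{Ke} J. P. Keener.
Propagation and its failure in coupled systems of discrete excitable cells.
\emph{SIAM J. Appl. Math.} 47 (1987), 556--572.

\bibitem{M} C. McDiarmid.
On the method of bounded differences.
In \emph{Surveys in Combinatorics 1989}, Cambridge Univ. Press, 148--188.

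\bibitem{N} C. M. Newman.
Normal fluctuations and the FKG inequalities.
\emph{Comm. Math. Phys.} 74 (1980), 119--128.

\bibitem{PS} R. Peled and W. Samotij.
Odd cutsets and the hard-core model on $\Z^d$.
\emph{Ann. Inst. H. Poincar\'e Probab. Statist.} 50 (2014), 975--998.

\bibitem{T} A. L. Toom.
Stable and attractive trajectories in multicomponent systems.
In \emph{Multicomponent Random Systems}, Dekker (1980), 549--575.

\bibitem{W} D. Weitz.
Counting independent sets up to the tree threshold.
In \emph{Proc. 38th STOC} (2006), 140--149.

\end{thebibliography}
\end{document}
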